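# Buildings that are not Ramanujan

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mohanty and O'Donnell asked which infinite graphs $X$ have infinitely many finite quotients whose eigenvalues, with boundedly many exceptions, are at most the spectral radius $\rho(X)$. For the $1$-skeleton of a Bruhat–Tits building, this property is necessary for an infinite family of Ramanujan complexes to exist. We prove that it fails for every $p$-adic building of dimension at least two and of absolute type $B_n$ $(n\ge5)$, $C_n$ $(n\ge3)$, $D_n$ $(n\ge 6)$, $E_7$, $E_8$ or $F_4$. There is a $\delta>0$ such that the number of eigenvalues above $\rho(X)+\delta$ tends to infinity along every sequence of distinct finite quotients. Consequently, in dimension seven or more, infinite families of Ramanujan complexes can come only from linear and unitary groups. We also rule out Ramanujan towers over the two-dimensional buildings of $\mathrm{Sp}_4$ and $G_2$, and near-optimal spectral gaps for the corresponding higher-rank locally symmetric spaces in the first list of types.

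## 1 Introduction

Consider three infinite graphs: the $3$-regular tree, the $1$-skeleton of the building of $\mathrm{SL}_3(\mathbb F_p(\!(t)\!))$, and the $1$-skeleton of the building of $\mathrm{Sp}_6(\mathbb Q_p)$. Each such $X$ has infinitely many finite quotients. By the Alon–Boppana argument, a large quotient has many eigenvalues above $\rho(X)-\varepsilon$. Is $\rho(X)$ the right threshold?

For the tree it is, because Ramanujan graphs exist. For the second graph it is, because Ramanujan complexes exist. We show that for the third it is not. There is a $\delta>0$ such that, for any $m$, all but finitely many quotients have $m$ eigenvalues of size at least $\rho(X)+\delta$. The same holds for every Dynkin type other than $A_n$ and seven types of small rank.

The cause is geometric. Every large finite quotient contains the image of a smaller building. This image occupies a vanishing fraction of the vertices, but so many walks stay near it that it creates large eigenvalues. Most of our work goes into finding such a subcomplex in *every* quotient.

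**Motivations.** Mohanty and O'Donnell [MO19] constructed spectrally optimal quotients of many tree-like graphs, and suggested high-dimensional expanders as a further target. Buildings are the main source of such expanders. The theory of Ramanujan complexes has been developed for buildings of all types [LLP20], but the infinite families known to us all come from groups of type $A$. Our theorem shows that, apart from small ranks, no construction can remove this restriction.

## 2 Ramanujan quotients of buildings

Let $k$ be a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field of size $q$. Let $\mathbf G$ be a simply connected, absolutely almost simple $k$-group of $k$-rank $r\ge2$. Its *type* means its Dynkin type over $\bar k$, so unitary groups have type $A$.

Write $G=\mathbf G(k)$, $\mathfrak g$ for its Lie algebra, and $\mathcal B$ for its building, which has dimension $r$. Let $X$ be the $1$-skeleton of $\mathcal B$, with adjacency operator $A$ and spectral radius $\rho$. Fix a vertex $o$, with stabilizer $K\le G$.

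**Definition 2.1.** A *finite quotient* of $X$ is a graph $\Gamma\backslash X$, where $\Gamma\le \operatorname{Aut}(\mathcal B)$ acts freely and cocompactly on $\mathcal B$. Its eigenvalues are $\lambda_1\ge\lambda_2\ge\cdots$. It is *$m$-quasi-Ramanujan* if $\lambda_{m+1}\le\rho$.

Thus our coverings respect the simplices, as is usual for complexes. The graph coverings of [MO19] are not required to do so.

There are infinitely many finite quotients [BH78], and the image of $G$ has finite index in $\operatorname{Aut}(\mathcal B)$ [Tit74]. In a *Ramanujan complex*, the only eigenvalues outside the spectrum of $X$ come from functions of the vertex type. Its $1$-skeleton is therefore $(r+1)$-quasi-Ramanujan.

### 2.1 Constructions

Interlacing polynomials give quasi-Ramanujan quotients of universal covering trees [MSS15] and of additive products [MO19]. Random lifts come within $\varepsilon$ of the bound [BC19], and random regular graphs meet it with probability bounded away from zero [HMY24]. Hyperbolic surfaces can have near-optimal spectral gap [HM23]. Ramanujan complexes of type $A$ were constructed in [Li04, LSV05]; see also [EP22].

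### 2.2 Obstructions

Some trees cover no Ramanujan graph [LN98], but there boundedly many exceptional eigenvalues suffice. For buildings it has long been known that *some* quotients are not Ramanujan.

The closest work to ours is that of Burger, Li and Sarnak [BLS92], who use rational subgroups to produce non-tempered spectrum in sufficiently deep congruence covers. This does not exclude a well-chosen infinite family, and type $A$ buildings have quotients of both kinds. Magee and de la Salle [MdlS24] use fixed vectors of a subgroup, with the congruence subgroup property, to obstruct strong convergence for $\mathrm{SL}_4(\mathbb Z)$. That concerns one lattice, whereas we must treat all lattices in $G$.

### 2.3 Results and technical overview

**Theorem 2.2.** *Suppose that $\mathbf G$ has one of the types*
$$B_n\ (n\ge5),\qquad C_n\ (n\ge3),\qquad D_n\ (n\ge6),\qquad E_7,\qquad E_8,\qquad F_4. \tag{1}$$
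*There is a $\delta>0$ such that, for every $m$, all but finitely many finite quotients of $X$ satisfy $\lambda_m\ge\rho+\delta$.*

**Corollary 2.3.** *A $p$-adic building of dimension at least seven that covers infinitely many Ramanujan complexes is the building of a group of type $A$.*

In positive characteristic, simple groups outside type $A$ of rank at least two have no cocompact lattices at all [BH78, Mar91].

**Theorem 2.4.** *Suppose that $\mathbf G$ is split of type $B_2=C_2$, $B_4$ or $G_2$. Then the conclusion of Theorem 2.2 holds for the quotients that cover any one fixed finite quotient of $\mathcal B$.*

**Theorem 2.5.** *Consider the symmetric space of a split real group of one of the types (1), and let $\lambda_0$ be the bottom of its Laplace spectrum. There is a $\delta>0$ such that every closed manifold it covers, of large enough volume, has a nonzero Laplace eigenvalue at most $\lambda_0-\delta$.*

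We do not settle types $B_3,D_4,D_5,E_6$, or arbitrary sequences in types $B_2,B_4,G_2$.

Sections 3 and 4 show that many large eigenvalues appear when a sufficiently large subgroup $H$ has a compact orbit of small relative volume in $\Gamma\backslash G$. To find this orbit, we place $\Gamma$ in a maximal lattice.

Section 5 provides every maximal lattice with an involution, modulo the centre, whose centralizer is large. If the maximal lattices vary, Benjamini–Schramm convergence forces the orbit of that centralizer to be small. If the maximal lattice is fixed, the congruence subgroup property reduces the problem to finding a small double coset in a profinite group. We do this in Section 6.

## 3 Wide subgroups

For a cocharacter $\alpha$ acting on a space $V$, let $w_V(\alpha)$ be the sum of its positive weights, with multiplicity.

**Definition 3.1.** Let $H$ be the group of $k$-points of a connected reductive subgroup $\mathbf H\le\mathbf G$, with Lie algebra $\mathfrak h$. We call $H$ *wide* if there are commuting $k$-cocharacters $\alpha$ of $\mathbf H$ and $\beta\ne0$ of $\mathbf G$ such that

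- **(W1)** $w_{\mathfrak h}(\alpha)>w_{\mathfrak g/\mathfrak h}(\alpha)$;
- **(W2)** $\mathfrak g=\mathfrak h+\mathfrak p_\beta$, where $\mathfrak p_\beta$ is the sum of the nonpositive weight spaces of $\beta$.

Condition (W1) is the non-temperedness criterion of Benoist and Kobayashi [BK15]. We will use (W2) as in the wavefront lemma of Eskin and McMullen [EM93].

A positive solution of $Au=\lambda u$ satisfies $u(y)\le\lambda u(x)$ whenever $x\sim y$. This Harnack inequality lets us take pointwise limits of normalized positive eigenfunctions.

**Lemma 3.2.** *Let $u>0$ be $K$-invariant, with $Au=\lambda u$ and $\lambda\le\rho$. For any $k$-cocharacter $\alpha$, put $a=\alpha(\varpi)$. Then, as $t\to\infty$,*
$$u(a^to)\le q^{-t\,w_{\mathfrak g}(\alpha)/2+o(t)} .$$

*Proof.* Let $S$ be a maximal split torus containing $\alpha$, and suppose first that $\alpha$ is regular. Let $N$ be the unipotent group formed from its positive weights. Let $L\cong\mathbb Z^r$ be the group of values at $\varpi$ of the cocharacters of $S$. Since $LN$ is cocompact in $G$, the group $L$ has finitely many orbits on $N\backslash X$.

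Give the vertex $Nx$ the mass $\omega(x)=1/\operatorname{vol}(N_x)$, where $N_x$ is the stabilizer. As $N$ is unimodular, $\widetilde A=\omega^{1/2}A\,\omega^{-1/2}$ is a symmetric matrix on $N\backslash X$. Elements of $L$ multiply $\omega$ by constants, so $\widetilde A$ is $L$-periodic. In particular, $\omega(ax)=q^{w_{\mathfrak g}(\alpha)}\omega(x)$.

Closed walks project to closed walks, so $\|\widetilde A\|\ge\rho$. By Perron–Frobenius and the amenability of $L$, there is a positive periodic eigenvector $v_*$ with eigenvalue $\|\widetilde A\|$.

Suppose that $v>0$ is $N$-invariant and $Av=\lambda v$. The Schur test gives $\|\widetilde A\|\le\lambda$, so equality holds. Thus $\omega^{1/2}v/v_*$ is a positive harmonic function for an irreducible, reversible, $\mathbb Z^r$-periodic walk of finite range. Such a function is constant, for example by [Del99]. Hence $v(ao)=q^{-w_{\mathfrak g}(\alpha)/2}v(o)$.

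For each $n\in N$, we have $a^tna^{-t}\in K$ for large $t$. So every limit point of $u(a^t\,\cdot)/u(a^to)$ is a function $v$ as above. It follows that $u(a^{t+1}o)/u(a^to)\to q^{-w_{\mathfrak g}(\alpha)/2}$, which proves the regular case.

In general, fix a regular $\alpha_0$ and apply this to $j\alpha+\alpha_0$ for large $j$. By Harnack,
$$u(a^{jt}o)\le C^t q^{-jt\,w_{\mathfrak g}(\alpha)/2}$$
for large $t$, with $C$ independent of $j$. Let $j\to\infty$. ∎

**Proposition 3.3.** *Let $H$ be wide and put $b=\beta(\varpi)$. There are $\delta>0$ and $R$ such that, for every $t\ge0$, some nonzero $H$-invariant function $f_t\ge0$, supported on $H\cdot\operatorname{Ball}(b^to,R)$, satisfies*
$$Af_t\ge(\rho+2\delta)f_t .$$

*Proof.* The image of this ball in $H\backslash X$ is finite and connected. We take $f_t$ to be its Perron eigenfunction, extended by zero.

If no $\delta$ and $R$ work, there are $t_j$ and $R_j\to\infty$ for which the Perron eigenvalue is at most $\rho+o(1)$. Translate the eigenfunctions by $b^{-t_j}$, normalize them at $o$, and pass to a subsequence. In the limit we obtain $u>0$ on $X$ with $Au=\lambda u$ and $\lambda\le\rho$.

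We may also assume that $\operatorname{Ad}(b^{-t_j})\mathfrak h$ converges to a subspace $\mathfrak h'$. Since $\alpha$ and $\beta$ commute, $u$ is invariant under $a=\alpha(\varpi)$, and $\mathfrak h'$ is $\alpha$-stable with the same weights as $\mathfrak h$. Moreover, $u$ is invariant under $\exp Y$ for every small $Y\in\mathfrak h'$.

Choose an $\alpha$-stable complement $\mathfrak q$ to $\mathfrak h'$. Suppose that $Y\in\mathfrak h'$, $Y'\in\mathfrak q$ and $\operatorname{Ad}(a^{-s})Y'$ all lie in a fixed small neighbourhood of zero. Then
$$u\big(\exp(Y)\exp(Y')a^so\big)=u\big(a^s\exp(\operatorname{Ad}(a^{-s})Y')\,o\big)=u(o).$$
These elements $\exp(Y)\exp(Y')$ form a subset of $K$ of measure at least $c\,q^{-s\,w_{\mathfrak g/\mathfrak h}(\alpha)}$.

Applying Lemma 3.2 to the $K$-average of $u$ gives $w_{\mathfrak g/\mathfrak h}(\alpha)\ge w_{\mathfrak g}(\alpha)/2$. This contradicts (W1). ∎

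For centralizers of involutions, (W2) is easy to check.

**Fact 3.4.** *Let $\sigma\in G$ have central square, and let $\mathbf H$ be its centralizer. Suppose that $\alpha$ satisfies (W1). Suppose also that $\sigma$ normalizes, but does not centralize, a $k$-isotropic almost simple subgroup $\mathbf M$ commuting with $\alpha$. Then $H$ is wide.*

Indeed, $\mathbf H$ is connected and reductive because $\mathbf G$ is simply connected. A nontrivial involution of $\mathbf M$ inverts some nonzero $k$-cocharacter $\beta$ [HW93, §4]. If $Y$ has positive $\beta$-weight, then $Y=(Y+\sigma Y)-\sigma Y\in\mathfrak h+\mathfrak p_\beta$.

## 4 Thin orbits create eigenvalues

Write $\mu$ for the invariant probability measure on a quotient $\Gamma\backslash G$.

**Definition 4.1.** A sequence of cocompact lattices $\Gamma_i\le G$ is *$H$-thin* if

- **(T1)** $\Gamma_i\cap H$ is cocompact in $H$;
- **(T2)** $\mu(\Gamma_i\backslash\Gamma_iH\Omega)\to0$ for every compact $\Omega\subset G$;
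- **(T3)** the multiplicities $n_i(g)=\big|(\Gamma_i\cap H)\backslash(\Gamma_i\cap HKg^{-1})\big|$ are bounded uniformly in $i$ and $g$.

**Proposition 4.2.** *Let $H$ be wide, with $\delta$ as in Proposition 3.3. Let $X_i$ be finite quotients of $X$, and let $\Gamma_i\le G$ be the preimages of their deck groups. If $(\Gamma_i)$ is $H$-thin, then for each $m$ we have $\lambda_m(X_i)\ge\rho+\delta$ for all large $i$.*

*Proof.* The coverings $\Gamma_i\backslash X\to X_i$ have bounded degree. Put $d_i=\mu(\Gamma_i\backslash\Gamma_iHK)$, which tends to zero.

We construct $m$ functions on $X_i$, one at a time, each with Rayleigh quotient at least $\rho+\delta$. Their supports will be pairwise disjoint and nonadjacent, and will have density $O(d_i)$. The min–max principle then finishes the proof.

Let $Z_i\subset X$ be the preimage of the set of vertices within distance $R+1$ of the supports already chosen. The set $\widehat Z_i=\{\Gamma_ig:go\in Z_i\}$ has measure $O(d_i)$. Let $\nu_i$ be the $H$-invariant probability measure on $\Gamma_i\backslash\Gamma_iH$. We claim that
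$$\nu_i\{y:yb^t\in\widehat Z_i\}\le C\,(d_i+\eta_t), \tag{2}$$
where $\eta_t\to0$ and $C$ is independent of $i$ and $t$.

Let $\psi_i$ be the density of $y\kappa$, where $y\sim\nu_i$ and $\kappa$ is uniform in $K$. Unfolding shows that $\psi_i$ is proportional to the integer-valued function $n_i$. Its support has measure $d_i$, so (T3) gives $\|\psi_i\|_2^2=O(1/d_i)$.

Choose a small compact open subgroup $U$ of the parabolic with Lie algebra $\mathfrak p_\beta$, so that $b^{-t}Ub^t\subset K$ for all $t\ge0$. Replacing $y$ by $yu$, with $u$ uniform in $U$, does not change the event in (2). By (W2), the set $(H\cap K)U$ is open in $K$, so the law of $yu$ has density $O(\psi_i)$. The left side of (2) is therefore at most a constant times
$$\int\psi_i(z)\,1_{\widehat Z_i}(zb^t)\,d\mu(z)\le\mu(\widehat Z_i)+\eta_t\,\|\psi_i\|_2\,\mu(\widehat Z_i)^{1/2}.$$
Here we used higher rank: matrix coefficients of $K$-fixed unit vectors decay uniformly over all unitary representations without invariant vectors [Oh02]. This proves (2).

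Regard $f_t$ as a finitely supported function on $(\Gamma_i\cap H)\backslash X$. Its Rayleigh quotient is at least $\rho+2\delta$. Set it to zero at every vertex whose image in $X_i$ is within distance one of an earlier support.

Let $x\in\operatorname{Ball}(b^to,R)$ and $h\in H$. If $hx$ is deleted, then $hb^to\in Z_i$. Since $f_t$ is constant on $H$-orbits, (2) bounds the fraction of $\|f_t\|^2$ that is lost. For one large fixed $t$ and all large $i$, the remaining function $f$ thus has Rayleigh quotient at least $\rho+\delta$.

Finally, define $F(z)=\big(\sum_{x\mapsto z}f(x)^2\big)^{1/2}$ on $X_i$. Then $\|F\|=\|f\|$, and Cauchy–Schwarz over the lifts of each edge gives $\langle AF,F\rangle\ge\langle Af,f\rangle$. The support of $F$ lies within bounded distance of the image of $Ho$, so it has density $O(d_i)$. ∎

## 5 Rational subgroups

In Sections 5 and 6, and in Proposition 7.1, we also allow $k=\mathbb R$ with $\mathbf G$ split. In that case we omit (T3) from the definition of thinness.

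Consider a cocompact lattice in $G$. Margulis's arithmeticity theorem [Mar91] supplies a totally real field $F$, a place $v_0$ with $F_{v_0}\cong k$, and an $F$-form of the group, which we again call $\mathbf G$. This form is $F$-anisotropic. It is compact at every place in the set $\Sigma$ of real places other than $v_0$.

Let $\mathbb A$ be the ring of finite adeles of $F$ with $v_0$ omitted. By strong approximation, $\mathbf G(F)$ is dense in $\mathbf G(\mathbb A)$. We refer to [PR94] for this and for the classification of $F$-forms.

**Definition 5.1.** A connected reductive $F$-subgroup $\mathbf H$ is *unfactorable* if, over $\mathbb C$, no proper reductive subgroup $\mathbf L$ satisfies $\mathfrak h+\mathfrak l=\mathfrak g$. It is *degenerate* over a field $\kappa$ if, for every proper parabolic $\kappa$-subgroup $\mathbf P$, some $g\in\mathbf G(\kappa)$ satisfies $\mathfrak h+\operatorname{Ad}(g)\mathfrak p\ne\mathfrak g$.

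We use Onishchik's classification [Oni69]. A simple complex Lie algebra that is a sum of two proper reductive subalgebras is $\mathfrak{sl}_{2n}$, $\mathfrak{so}_7$ or $\mathfrak{so}_8$, or else it is $\mathfrak{so}_{2n}$ and one summand is $\mathfrak{so}_{2n-1}$.

### 5.1 An involution adapted to all finite places

**Proposition 5.2.** *If $\mathbf G$ has one of the types (1), there is a noncentral $\sigma\in\mathbf G(F)$, with central square and centralizer $\mathbf H$, such that:*

1. *at every finite $v\ne v_0$, $\sigma$ is a central element times an element of an $F_v$-split torus;*
2. *$H=\mathbf H(k)$ is wide;*
3. *$\mathbf H$ is unfactorable, and is degenerate over $F_v$ for every finite $v\ne v_0$.*

*Proof.* Let $Q$ be the quaternion algebra ramified exactly at $\Sigma$ if $|\Sigma|$ is even, and at $\Sigma\cup\{v_0\}$ otherwise.

**Classical types: construction.** Here $\mathbf G$ is attached to a space $V$ with a form. We find a nondegenerate subspace $W$ that is hyperbolic at every finite $v\neq v_0$ and accounts for four dimensions of the standard representation over $\bar F$.

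*Quadratic spaces.* Scale $V$ to be positive definite on $\Sigma$, and let $W$ be the norm form of $Q$. It embeds in $V$ at each finite place because its codimension is at least three. It embeds at each real place by comparison of signatures. Hasse–Minkowski gives an embedding over $F$.

*Hermitian spaces over a quaternion algebra (type $C_n$).* Take any nondegenerate $W$ of rank two. It is hyperbolic at every finite place.

*Skew-hermitian spaces over a quaternion division algebra $D$ (type $D_n$).* The algebra $D$ splits at every real place, so it ramifies at some finite place $v_1$. Write $V=\langle\mathsf i\rangle\perp V'$, with $\mathsf i$ a pure quaternion. Put $e=\mathsf i^2$, which is negative on $\Sigma$.

The field $F(\mathsf i)$ is nonsplit on $\Sigma\cup\{v_1\}$. We may therefore choose $c\in F^\times$ so that the algebra $(e,c)$ ramifies on $\Sigma$, possibly at $v_1$, and nowhere else. Then $c<0$ on $\Sigma$.

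At every $v\notin\Sigma$ we have $\langle\mathsf i\rangle\cong\langle c\,\mathsf i\rangle$. If $(e,c)$ splits at $v$, use an element of $F_v(\mathsf i)$ of norm $c$. Otherwise $D_v\cong(e,c)_v$, and we use an element anticommuting with $\mathsf i$ whose square is $c$.

So $V'\perp\langle c\,\mathsf i\rangle$ is isometric to the isotropic space $V$ at each place outside $\Sigma$. It is isotropic on $\Sigma$ because $c<0$. The Hasse principle for isotropy holds in rank at least three [Sch85, Ch. 10, §4]. Hence $V'$ represents $-c\,\mathsf i$, and we take $W=\langle\mathsf i,-c\,\mathsf i\rangle$.

In each case, consider the isometry equal to $-1$ on $W$ and $1$ on $W^\perp$. At every finite $v\ne v_0$, it is the value at $-1$ of a cocharacter with coordinates $(1,1,0,\dots,0)$. That cocharacter lifts to the simply connected group. The obstruction in $F^\times/F^{\times2}$ to lifting the isometry is thus trivial at almost all places, and hence trivial. Any lift $\sigma\in\mathbf G(F)$ satisfies item 1.

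**Classical types: wideness.** Over $\bar k$, we have $\mathfrak g/\mathfrak h=W\otimes W^\perp$.

In the orthogonal cases, write $\mathfrak g\otimes\bar k=\mathfrak{so}_N$. The space $W^\perp$ is isotropic over $k$. Let $\alpha$ act with weights $\pm1$ on one hyperbolic plane in it, doubling $\alpha$ if this is needed to lift it. Before doubling, weight $1$ has multiplicity $j=1$ in the quadratic case and $j=2$ in the quaternionic case. Thus
$$w_{\mathfrak h}(\alpha)=j(N-5-j),\qquad w_{\mathfrak g/\mathfrak h}(\alpha)=4j .$$
So (W1) holds when $N>9+j$, which (1) guarantees. Apply Fact 3.4 with $\mathbf M$ the group of the orthogonal complement of this plane.

In type $C_n$, put $\ell=n-2$. Both $W$ and $W^\perp$ are isotropic over $k$, since $r\ge2$. Let $I$ be the sum of a maximal isotropic subspace of each. Let $\alpha$ have weight $1$ on $I$, weight $-1$ on a similarly chosen dual subspace, and weight $0$ on the remainder. The multiplicity $j$ of weight $1$ in $W^\perp$ is $\ell$ or $\ell-1$, so
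$$w_{\mathfrak h}(\alpha)=6+j(2\ell-j+1)\ge\ell^2+\ell+4>4\ell=w_{\mathfrak g/\mathfrak h}(\alpha).$$
Apply Fact 3.4 with $\mathbf M=\mathrm{SL}(I)$.

**Exceptional types.** Double $Q$ to an octonion algebra $\mathbb O$ that is definite exactly on $\Sigma$. Write $\mathcal J(C)$ for the Jordan algebra of hermitian $3\times3$ matrices over $C$. By the Hasse principle for adjoint groups, forms of $F_4$, $E_7$ and $E_8$ are determined by their completions. This gives the following descriptions.

In type $F_4$, we have $\mathbf G=\operatorname{Aut}\mathcal J(\mathbb O)$. Let $\sigma$ be conjugation by $\operatorname{diag}(1,-1,-1)$. Its centralizer is a form of $\mathrm{Spin}_9$ that is split outside $\Sigma$, which proves item 1.

The quotient $\mathfrak g/\mathfrak h$ is the spin representation. For $\alpha=(1,1,0,0)$ we get $w_{\mathfrak h}=12$ and $w_{\mathfrak g/\mathfrak h}=4$. Weight zero occurs in $\mathfrak g/\mathfrak h$, so $\sigma$ acts nontrivially on a simple factor of the split group centralizing $\alpha$. Fact 3.4 applies.

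In types $E_7$ and $E_8$, the Tits construction [Tit66] gives
$$\mathfrak g=\operatorname{Der}\mathbb O\ \oplus\ (\mathbb O_0\otimes J_0)\ \oplus\ \operatorname{Der}J,$$
where the subscript denotes trace zero. For $E_8$ we take $J=\mathcal J(\mathbb O)$. For $E_7$ we take $J=\mathcal J(D)$, where the quaternion algebra $D$ is the Tits algebra of $\mathbf G$.

Let $\sigma\in\operatorname{Aut}\mathbb O$ act as $1$ on $Q$ and as $-1$ on $Q^\perp$. It lies in a split torus wherever $Q$ splits, which proves item 1. Let $\alpha$ be a nonzero $k$-cocharacter of the isotropic group $\operatorname{Aut}J$, doubled if necessary. The eigenspaces of $\sigma$ on $\mathbb O_0$ have dimensions $3$ and $4$, so
$$w_{\mathfrak h}(\alpha)-w_{\mathfrak g/\mathfrak h}(\alpha)=w_{\operatorname{Der}J}(\alpha)-w_{J_0}(\alpha).$$
The nonzero weights of $J_0$ are the short roots of $\operatorname{Aut}J$, each occurring once. The difference is therefore the contribution of the long roots, which is positive. Apply Fact 3.4 with $\mathbf M=\operatorname{Aut}\mathbb O$.

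**Item 3.** Of the types (1), only $D_n$ occurs in Onishchik's list. There $\mathfrak h=\mathfrak{so}_4\oplus\mathfrak{so}_{2n-4}$ is not $\mathfrak{so}_{2n-1}$. Nor can it be the other summand, because $\mathbf H$ has no open orbit on the unit sphere. So $\mathbf H$ is unfactorable.

By item 1, every proper $F_v$-parabolic has a rational conjugate $\mathbf P$ containing $\sigma$. If $\mathfrak h+\mathfrak p=\mathfrak g$, then $\sigma$ acts trivially on $\mathfrak g/\mathfrak p$. Being semisimple, it then acts trivially on an opposite nilradical, and by duality on the nilradical of $\mathfrak p$. These generate $\mathfrak g$, so $\sigma$ is central, a contradiction. ∎

### 5.2 Three types of small rank

**Proposition 5.3.** *Suppose that $\mathbf G$ has type $B_2$, $B_4$ or $G_2$ and is split over $k$. Let $V$ be its standard quadratic space, and let $\mathbf H_u$ be the stabilizer of an anisotropic vector $u\in V$. Every $\mathbf H_u$ is wide and unfactorable. We can choose $u$ to make it degenerate at any prescribed finite set of finite places. We can also choose $u$ to make it degenerate at almost all places.*

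*Proof.* These types are absent from Onishchik's list.

In type $B_n$, take $\beta$ from a hyperbolic plane over $k$ containing $u$, and $\alpha$ from a hyperbolic plane orthogonal to it. The two sides of (W1) are in ratio $(2n-2):1$.

In type $G_2$, the group is transitive on vectors of a given nonzero norm. We may thus put $u$ in the span of the two extreme weight vectors of a short coroot $\beta$. Let $\alpha$ be the orthogonal long coroot. The two sides of (W1) are $4$ and $2$.

In both cases $\mathfrak p_\beta u=u^\perp$, which is (W2).

Each proper parabolic stabilizes a nonzero isotropic subspace $I$. If $I\subset u^\perp$, its $\mathbf H_u$-orbit is not open, so it suffices to move $I$ into $u^\perp$. For $G_2$ we have $\dim I\le2$, so $I^\perp$ represents every norm, and any $u$ works.

For $B_n$, Witt's theorem lets us move $I$ whenever the anisotropic part of $V_v$ represents the norm of $u$. Weak approximation arranges this at finitely many places. For almost all places, scale $V$ to be positive on $\Sigma$ and take $u$ of norm $\det V$. This works because $n$ is even. ∎

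## 6 Small double cosets

Put $\mathbf R=\operatorname{Res}_{F/\mathbb Q}\mathbf G$, with Lie algebra $\mathfrak r$. We also write $\mathbf H$ for its own restriction of scalars.

**Lemma 6.1.** *Let $\kappa$ be a field of characteristic zero. Suppose that $\mathbf H$ is unfactorable, and is degenerate in $\mathbf R$ over $\kappa$. For every proper algebraic $\kappa$-subgroup $\mathbf L<\mathbf R$, there is a $g\in\mathbf R(\kappa)$ such that $\mathbf Hg\mathbf L$ is not Zariski dense. The same holds for any product of $\kappa$-simple factors of $\mathbf R$.*

*Proof.* If $\mathbf L^\circ$ is not reductive, then $\mathbf L$ lies in a proper $\kappa$-parabolic [BT71], and degeneracy applies.

Otherwise, suppose that $\mathbf H\mathbf L$ is dense, and work over $\bar\kappa$. Generic double cosets of two reductive subgroups are closed [Lun72]. An open double coset is therefore all of $\mathbf R$, and so $\mathfrak r=\mathfrak h+\mathfrak l$.

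Since $\mathbf H$ is unfactorable, $\mathfrak l$ surjects onto each simple factor. As $\mathfrak l$ is proper, its projection to some pair of factors is the graph of an isomorphism $\phi$. In one factor we then have $\mathfrak g=\mathfrak h+\phi(\mathfrak h)$, which is again impossible. ∎

**Proposition 6.2.** *Let $\mathbf G$ be as in Proposition 5.2 or 5.3. Let $U=\prod_vU_v\le\mathbf G(\mathbb A)$ be compact and open, and let $U_i\le U$ be open subgroups with index tending to infinity. After passing to a subsequence, there are a $\mathbf G(F)$-conjugate $\mathbf H$ of one of the subgroups in those propositions, and elements $a_i\in U$, such that*
$$\operatorname{vol}\big((\mathbf H(\mathbb A)\cap U)\,a_iU_i\big)\to0 .$$

*Proof.* It suffices to find $a_i$ in one fixed coset $aU$ with $\operatorname{vol}(Ca_iU_i)\to0$ for every compact $C\subset\mathbf H(\mathbb A)$. Strong approximation then lets us take $a$ rational and conjugate $\mathbf H$ by it.

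In this proof $p$ ranges over all rational primes. Let $U_p$ be the product of the factors of $U$ above $p$, and let $U_{i,p}$ be the projection of $U_i$ to it. For large $p$, we have $U_p=\mathbf R(\mathbb Z_p)$, and no proper closed subgroup surjects onto $\mathbf R(\mathbb F_p)$ [LS03, Window 9].

**Case 1: $[U_p:U_{i,p}]$ is unbounded for some $p$.** Pass to a subsequence along which the index tends to infinity and $U_{i,p}$ converges to a closed subgroup $L$ in the Hausdorff topology.

The group $L$ is not open. Otherwise it contains a finitely generated open pro-$p$ subgroup $L_0$. Then $U_{i,p}\cap L_0$ eventually surjects onto the Frattini quotient of $L_0$, which forces $U_{i,p}\supseteq L_0$.

So the Lie algebra of $L$ is proper. If it is not an ideal, then $L$ lies in its normalizer. If it is an ideal, then $L$ has finite image in some simple factor. Either way, $L$ lies in a proper algebraic $\mathbb Q_p$-subgroup.

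Choose $\mathbf H$ degenerate at the places $v\ne v_0$ above $p$, and take $g$ from Lemma 6.1. The compact set $C_pgL$ has measure zero, where $C_p$ is the projection of $C$. Each neighbourhood of it eventually contains $C_pgU_{i,p}$. Thus $a_i=g$ works.

**Case 2: along a subsequence, $U_{i,p_i}\ne U_{p_i}$ with $p_i\to\infty$.** The reduction $L_i$ of $U_{i,p_i}$ is a proper subgroup of $\mathbf R(\mathbb F_{p_i})$. We claim that a subgroup of bounded index in $L_i$ stabilizes a subspace $\mathfrak m_i\subset\mathfrak r(\mathbb F_{p_i})$ that is not an ideal.

Consider the span of the logarithms of the elements of order $p_i$ in $L_i$. It is proper, since otherwise Nori's theorem [Nor87, Theorem B] gives $L_i=\mathbf R(\mathbb F_{p_i})$. If it is not an ideal, take it as $\mathfrak m_i$.

If it is an ideal, the image of $L_i$ in some simple factor has order prime to $p_i$. By Jordan's theorem, this image has an abelian subgroup of bounded index. Take $\mathfrak m_i$ to be the fixed space, in that factor, of a noncentral element of this subgroup. If there is no such element, take any line in the factor. This proves the claim.

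Choose $\mathbf H$ degenerate at almost all places. It is then degenerate in $\mathbf R$ over $\mathbb F_p$ for all large $p$. Indeed, the varieties of parabolic subgroups are smooth and projective over $\mathbb Z_p$, and the condition $\mathfrak h+\mathfrak p\ne\mathfrak r$ survives reduction.

Let $\kappa$ be a nonprincipal ultraproduct of the fields $\mathbb F_{p_i}$. It has characteristic zero, and degeneracy passes to it by Łoś's theorem. The ultraproduct of the $\mathfrak m_i$ is not an ideal, so its stabilizer $\mathbf L$ is proper. Lemma 6.1 gives $g=(g_i)$ and a nonzero regular function vanishing on $\mathbf Hg\mathbf L$.

Along a subsequence, $\mathbf H(\mathbb F_{p_i})\,g_i\operatorname{Stab}(\mathfrak m_i)$ therefore lies in a hypersurface of $\mathbf R$ of bounded degree. So $\mathbf H(\mathbb F_{p_i})g_iL_i$ has density $O(1/p_i)$. Take $a_i\in U_{p_i}$ to be a lift of $g_i$.

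**One of the two cases occurs.** Otherwise, there is a $p_0$ such that $U_{i,p}=U_p$ for all $i$ and all $p>p_0$, and the remaining indices are bounded.

For large $p$, every nontrivial finite quotient of $U_p$ has a simple quotient of Lie type in characteristic $p$. That simple group is not a composition factor of any $U_{i,p'}$ with $p'\ne p$, since the nonabelian composition factors for $p'\le p_0$ have bounded order. By Goursat's lemma, $U_i\supseteq U_p$ for all $p$ beyond a fixed bound.

The product of the remaining factors has an open subgroup that is a product of pro-$p$ groups for distinct primes. A closed subgroup of such a product is the product of its projections. Hence $[U:U_i]$ is bounded, a contradiction. ∎

## 7 Thin orbits and proofs of Theorems 2.2 and 2.4

We need three theorems about lattices.

- **Maximal lattices** [BP89, Proposition 1.4]. Every cocompact lattice lies in a maximal lattice. In the notation of Section 5, the latter contains with finite index a group $\Lambda=\mathbf G(F)\cap\prod_vU_v$, in which each $U_v$ is parahoric.
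- **Benjamini–Schramm convergence** ([GL18] for $p$-adic $k$, [ABB+17] for $k=\mathbb R$). Let $\Gamma_i\le G$ be pairwise nonconjugate lattices containing the centre. For each compact set $\Omega$ disjoint from the centre, $\mu\{\Gamma_ig:g^{-1}\Gamma_ig\cap\Omega\ne\emptyset\}\to0$.
- **The congruence subgroup property** (Kneser, Rapinchuk, Tomanov; see [PR94, §9.5]). In rank $r\ge2$, the congruence kernel of $\Lambda$ is finite for types $B_n$ and $C_n$ $(n\ge2)$, $D_n$ $(n\ge5)$, $E_7$, $E_8$, $F_4$ and $G_2$.

The wide subgroups of Section 5 fall into finitely many $G$-conjugacy classes, even as $F$ varies. This is because $G$ has finitely many conjugacy classes of elements with central square and, in Proposition 5.3, finitely many orbits on anisotropic lines. Let $\mathcal H$ be a set of representatives.

**Proposition 7.1.** *Let $\Gamma_i\le G$ be cocompact lattices with covolume tending to infinity. Suppose either that $\mathbf G$ has one of the types (1), or that $\mathbf G$ is as in Theorem 2.4 and all $\Gamma_i$ lie in one lattice. After passing to a subsequence and conjugating each $\Gamma_i$, the sequence is $H$-thin for some $H\in\mathcal H$.*

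*Proof.* Choose maximal lattices $\Gamma_i^*\supseteq\Gamma_i$, using the same one throughout under the second hypothesis. After passing to a subsequence and conjugating, they are either pairwise nonconjugate or all equal.

**Pairwise nonconjugate maximal lattices.** Apply Proposition 5.2 to the $F$-form attached to $\Gamma_i^*$. By item 1, the resulting element fixes an apartment pointwise at each finite $v\ne v_0$. So it has a local conjugate in $U_v$. It already lies in $U_v$ for almost all $v$. By strong approximation, a rational conjugate of it lies in $\Lambda\subseteq\Gamma_i^*$.

After a further subsequence and conjugation in $G$, all $\Gamma_i^*$ contain the same element $\sigma$, with centralizer $H\in\mathcal H$. Conditions (T1)–(T3) pass to subgroups of finite index, so we check them for $\Gamma_i^*$.

A cocompact lattice meets the centralizer of each of its elements cocompactly. This is (T1).

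If $g\in\Gamma_i^*H\Omega$, then $g^{-1}\Gamma_i^*g$ meets the compact set $\{\omega^{-1}\sigma\omega:\omega\in\Omega\}$, which avoids the centre. Benjamini–Schramm convergence gives (T2).

The map $\gamma\mapsto(\gamma g)^{-1}\sigma(\gamma g)$ injects the cosets counted by $n_i(g)$ into $g^{-1}\Gamma_i^*g\cap K\sigma K$. The $p$-adic group $G$ has a torsion-free compact open subgroup, and a discrete group meets each of its cosets at most once. This gives (T3).

**A single maximal lattice $\Gamma^*$.** The groups $\Lambda_i=\Gamma_i\cap\Lambda$ have bounded index in $\Gamma_i$. Let $U_i$ be the closure of $\Lambda_i$ in $U=\prod_vU_v$. Since the congruence kernel is finite, $[U:U_i]\to\infty$.

Take $\mathbf H$ and $a_i$ from Proposition 6.2. As $\Lambda$ is dense in $U$, we may assume that $a_i\in\Lambda$. The reductive group $\mathbf H$ is $F$-anisotropic, so $\Lambda_H=\Lambda\cap H$ is cocompact in $H$. Write $H=\Lambda_H\Omega_0$ with $\Omega_0$ compact.

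By Proposition 6.2, the set $\Lambda_ia_i^{-1}\Lambda_H$ consists of $o([\Lambda:\Lambda_i])$ cosets of $\Lambda_i$. Each coset contributes at most $\operatorname{vol}(\Omega_0\Omega)$ to the volume of $\Lambda_i\backslash\Lambda_ia_i^{-1}H\Omega$. Hence the lattices $a_i\Gamma_ia_i^{-1}$ satisfy (T1) and (T2).

These lattices lie in $\Gamma^*$, so their multiplicity functions are at most that of $\Gamma^*$. The latter is a finite-valued function on the finite set $\Gamma^*\backslash G/K$. This gives (T3). ∎

*Proof of Theorems 2.2 and 2.4.* Let $\delta$ be the smallest of the constants from Proposition 3.3 for $H\in\mathcal H$. Suppose that infinitely many of the quotients in question have $\lambda_m<\rho+\delta$. The preimages in $G$ of their deck groups are cocompact lattices with covolume tending to infinity. Conjugation does not change the quotient graphs, so Proposition 7.1 gives an $H$-thin subsequence. This contradicts Proposition 4.2. ∎

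Corollary 2.3 follows, since a group of $k$-rank at least seven has type $A$ or one of the types (1).

## References

- [ABB+17] M. Abért, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet. On the growth of $L^2$-invariants for sequences of lattices in Lie groups. *Ann. of Math.* 185, 2017.
- [BC19] C. Bordenave, B. Collins. Eigenvalues of random lifts and polynomials of random permutation matrices. *Ann. of Math.* 190, 2019.
- [BH78] A. Borel, G. Harder. Existence of discrete cocompact subgroups of reductive groups over local fields. *J. Reine Angew. Math.* 298, 1978.
- [BK15] Y. Benoist, T. Kobayashi. Tempered reductive homogeneous spaces. *J. Eur. Math. Soc.* 17, 2015.
- [BLS92] M. Burger, J.-S. Li, P. Sarnak. Ramanujan duals and automorphic spectrum. *Bull. Amer. Math. Soc.* 26, 1992.
- [BP89] A. Borel, G. Prasad. Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups. *Publ. Math. IHÉS* 69, 1989.
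- [BT71] A. Borel, J. Tits. Éléments unipotents et sous-groupes paraboliques de groupes réductifs I. *Invent. Math.* 12, 1971.
- [Del99] T. Delmotte. Parabolic Harnack inequality and estimates of Markov chains on graphs. *Rev. Mat. Iberoam.* 15, 1999.
- [EM93] A. Eskin, C. McMullen. Mixing, counting, and equidistribution in Lie groups. *Duke Math. J.* 71, 1993.
- [EP22] S. Evra, O. Parzanchevski. Ramanujan complexes and golden gates in $PU(3)$. *Geom. Funct. Anal.* 32, 2022.
- [GL18] T. Gelander, A. Levit. Invariant random subgroups over non-Archimedean local fields. *Math. Ann.* 372, 2018.
- [HM23] W. Hide, M. Magee. Near optimal spectral gaps for hyperbolic surfaces. *Ann. of Math.* 198, 2023.
- [HMY24] J. Huang, T. McKenzie, H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.
- [HW93] A. Helminck, S. Wang. On rationality properties of involutions of reductive groups. *Adv. Math.* 99, 1993.
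- [Li04] W.-C. W. Li. Ramanujan hypergraphs. *Geom. Funct. Anal.* 14, 2004.
- [LLP20] E. Lubetzky, A. Lubotzky, O. Parzanchevski. Random walks on Ramanujan complexes and digraphs. *J. Eur. Math. Soc.* 22, 2020.
- [LN98] A. Lubotzky, T. Nagnibeda. Not every uniform tree covers Ramanujan graphs. *J. Combin. Theory Ser. B* 74, 1998.
- [LS03] A. Lubotzky, D. Segal. *Subgroup Growth.* Birkhäuser, 2003.
- [LSV05] A. Lubotzky, B. Samuels, U. Vishne. Ramanujan complexes of type $\tilde A_d$. *Israel J. Math.* 149, 2005.
- [Lun72] D. Luna. Sur les orbites fermées des groupes algébriques réductifs. *Invent. Math.* 16, 1972.
- [Mar91] G. Margulis. *Discrete Subgroups of Semisimple Lie Groups.* Springer, 1991.
- [MdlS24] M. Magee, M. de la Salle. $\mathrm{SL}_4(\mathbf Z)$ is not purely matricial field. *C. R. Math.* 362, 2024.
- [MO19] S. Mohanty, R. O'Donnell. $X$-Ramanujan graphs. arXiv:1904.03500.
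- [MSS15] A. Marcus, D. Spielman, N. Srivastava. Interlacing families I: Bipartite Ramanujan graphs of all degrees. *Ann. of Math.* 182, 2015.
- [Nor87] M. Nori. On subgroups of $\mathrm{GL}_n(\mathbf F_p)$. *Invent. Math.* 88, 1987.
- [Oh02] H. Oh. Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants. *Duke Math. J.* 113, 2002.
- [Oni69] A. Onishchik. Decompositions of reductive Lie groups. *Mat. Sb.* 80, 1969.
- [PR94] V. Platonov, A. Rapinchuk. *Algebraic Groups and Number Theory.* Academic Press, 1994.
- [Sch85] W. Scharlau. *Quadratic and Hermitian Forms.* Springer, 1985.
- [Tit66] J. Tits. Algèbres alternatives, algèbres de Jordan et algèbres de Lie exceptionnelles. *Indag. Math.* 28, 1966.
- [Tit74] J. Tits. *Buildings of Spherical Type and Finite BN-Pairs.* Springer, 1974.

## Appendix A. Locally symmetric spaces

Let $k=\mathbb R$, let $X=G/K$ be the symmetric space, and let $\Delta\ge0$ be its Laplacian.

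**Lemma A.1.** *If $H$ is wide, then $\Delta u=\lambda_0u$ has no positive $H$-invariant solution.*

*Proof.* Suppose that $u$ is one. Put $a=\alpha(e^{-1})$, and choose the base point $o$ on a maximal flat translated by $a$. Let $\bar u$ be the $K$-average of $u$.

Suppose first that $\alpha$ is regular. The limit of $\operatorname{Ad}(a^{-t})\operatorname{Lie}K$ contains $\operatorname{Lie}N$, so every limit of $\bar u(a^t\,\cdot)/\bar u(a^to)$ is $N$-invariant. On $N\backslash X\cong\mathbb R^r$, conjugation by the square root of the volume density turns $\Delta-\lambda_0$ into the Euclidean Laplacian, whose positive harmonic functions are constant. As in Lemma 3.2, we obtain
$$\bar u(a^to)\le e^{-t\,w_{\mathfrak g}(\alpha)/2+o(t)} .$$
The perturbation argument of that lemma extends this bound to singular $\alpha$.

Now let $\Omega$ be a compact neighbourhood of the identity. Write $g\in\Omega$ as $\kappa p$, with $\kappa\in K$ and $a^{-t}pa^t$ uniformly bounded for $t\ge0$. Harnack's inequality gives
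$$\int_\Omega u(ga^to)\,dg\le C\,\bar u(a^to).$$
The coordinates used in Proposition 3.3, together with Harnack, bound the same integral below by $c\,e^{-t\,w_{\mathfrak g/\mathfrak h}(\alpha)}$. This contradicts (W1). ∎

*Proof of Theorem 2.5.* Suppose that closed quotients $M_i$ have volume tending to infinity and spectral gap at least $\lambda_0-o(1)$. The image of $G$ has finite index in the isometry group of $X$. By Proposition 7.1, we may assume that the associated lattices $\Gamma_i\le G$ satisfy (T1) and (T2) for a wide subgroup $H$.

Fix $R$. By (T2), the image of $H\cdot\operatorname{Ball}(o,R)$ lies in a connected smooth domain occupying a fraction $o(1)$ of $M_i$. A function supported there is almost orthogonal to the constants. So the first Dirichlet eigenvalue $\theta_i$ of the domain is at least $\lambda_0-o(1)$.

Lift its positive eigenfunction to $X$ and average over the compact space $(\Gamma_i\cap H)\backslash H$. This gives an $H$-invariant positive solution of $\Delta u=\theta_iu$ on $H\cdot\operatorname{Ball}(o,R)$. Positivity implies that $\theta_i$ is at most the first Dirichlet eigenvalue of $\operatorname{Ball}(o,R)$, which tends to $\lambda_0$ as $R\to\infty$.

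Let $R\to\infty$ slowly with $i$, and normalize at $o$. Harnack's inequality and elliptic regularity give a limit that contradicts Lemma A.1. ∎
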